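# Scattering of gravitational waves near Minkowski space and antipodal matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the scattering map of the $(3+1)$-dimensional Einstein vacuum equation near Minkowski space. Every small news tensor on past null infinity which decays like $|v|^{-1-\delta}$, $0<\delta<\frac12$, is the incoming radiation of a causally geodesically complete vacuum spacetime. This spacetime is unique, and its outgoing news lies in the same function space. Modulo translations, the map from incoming to outgoing news is a bijection near zero. We show that it obeys the classical form of Weinberg's soft graviton theorem, and hence Strominger's antipodal matching law for the mass aspect. The proof rests on the existence, uniqueness and completeness of wave operators for small asymptotically flat initial data of any order $a>\frac12$.

## 1. Introduction

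We solve the scattering problem for the Einstein vacuum equation $\mathrm{Ric}(g)=0$ near $(3+1)$-dimensional Minkowski space. Weak gravitational radiation is prescribed freely on past null infinity $\mathscr I^-$. We show that it determines a unique global spacetime, and thereby the radiation on future null infinity $\mathscr I^+$.

The stability theorems of Christodoulou–Klainerman [CK], Lindblad–Rodnianski [LR] and Hintz–Vasy [HV] start from a Cauchy surface. They describe the radiation which reaches $\mathscr I^+$. They do not say which radiation fields occur, whether the radiation determines the spacetime, or how the fields on $\mathscr I^-$ and $\mathscr I^+$ are related. We answer these three questions.

Write $z=(t,x)\in\mathbb R^4$ and
$$\eta=-dt^2+dx^2,\quad r=|x|,\quad \omega=x/r,\quad u=t-r,\quad v=t+r,\quad s=\langle z\rangle=(1+t^2+r^2)^{1/2}.$$
Put $y_\pm=\max(\pm y,0)$. Tensors are always expressed in Cartesian components. Let $Z$ range over the generators of translations, rotations, boosts and scaling, and set $|f|_j=\sum_{|I|\le j}|Z^If|$. We write
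$$f=\mathcal O(w)\quad\text{if}\quad |f|_j\le C_jw\ \text{ for all } j.$$
We denote by $S^p$ the space of symbols of order $p$. On $\mathbb R_\sigma\times\mathbb S^2$ this means $|\partial_\sigma^j\nabla^iN|\le C_{ij}\langle\sigma\rangle^{p-j}$.

A tensor $N(\sigma,\theta)$ is *transverse traceless* (TT) if it is symmetric, tangent to $\mathbb S^2$ at $\theta$, and trace-free. Let $\Pi_\theta$ be the projection onto such tensors, and let $\mathcal N_\delta$ be the Fréchet space of TT tensors in $S^{-1-\delta}$. Finally, fix $\chi\in S^0(\mathbb R^4)$, even in $t$, which for $t\geq0$ equals $1$ on $U$ and is supported in $U'$, where
$$U=\{r\ge2,\ |u|\le r/2\},\qquad U'=\{r\ge1,\ |u|\le 3r/4\}.$$

**Definition 1.1.** Let $0<\delta<\frac12$. A *scattering solution* with incoming news $N^-\in\mathcal N_\delta$ and outgoing news $N^+\in\mathcal N_\delta$ is a smooth, globally hyperbolic, Ricci-flat metric on $\mathbb R^4$ such that
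$$g=\eta+\frac{\chi}{r}\,C^\pm(t\mp r,\omega)+\mathcal O\big(s^{-1-\delta/2}\langle(r-|t|)_+\rangle^{1/2}\big)\quad\text{for }\pm t\ge0,\tag{1.1}$$
where $C^-(v,\omega)=\int_{-\infty}^vN^-\,d\sigma$ and $C^+(u,\omega)=-\int_u^\infty N^+\,d\sigma$.

The vanishing of the shears $C^\pm$ at timelike infinity fixes the supertranslations. A translation by $(t_0,x_0)$ preserves the form (1.1) and replaces $N^\pm(\sigma,\omega)$ by $N^\pm(\sigma+t_0\mp\omega\cdot x_0,\omega)$. The remainder in (1.1) allows one to translate the future and the past independently. Thus $N^-$ can determine $N^+$ only up to a translation.

**Theorem 1.2.** *Let $0<\delta<\frac12$. There is a neighborhood $\mathcal U$ of $0$ in $\mathcal N_\delta$ such that the following holds for all $N^-\in\mathcal U$.*

1. *There exists a causally geodesically complete scattering solution with incoming news $N^-$. Its outgoing news $N^+$ tends to $0$ in $\mathcal N_\delta$ as $N^-$ does.*
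2. *Every scattering solution with incoming news $N^-$, small or not, is isometric to this one, and its outgoing news is a translate of $N^+$.*

Membership in $\mathcal U$ requires one seminorm to be small; the others need only be finite. Combining the theorem with its time reverse gives the scattering map.

**Corollary 1.3.** *The relation $N^-\mapsto N^+$ defines a bijection between two subsets of $\mathcal N_\delta/\mathbb R^4$, each of which contains the classes of all sufficiently small news tensors.*

In particular, every small element of $\mathcal N_\delta$ is radiated by some complete vacuum spacetime. Apart from smallness, there is no restriction on the memory $\int N^+du$, whether of electric or magnetic parity.

The closest earlier result is due to Wang [Wa]. She showed that in $n\ge4$ space dimensions the map from small Cauchy data to the radiation field in harmonic gauge is a local isomorphism. In those dimensions neither the mass nor the nonlinearity has a long range effect.

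In $3+1$ dimensions, Friedrich [Fr] and Chruściel–Paetz [CP] studied data on $\mathscr I^-$ near a conformally regular past timelike infinity. Kadar–Kehrberger [KK] solved a semiglobal scattering problem near spatial infinity, with data on an ingoing null cone and on part of $\mathscr I^-$. Dafermos–Holzegel–Rodnianski [DHR] constructed black hole spacetimes from exponentially decaying scattering data. For model equations with the weak null condition, scattering from infinity was developed by Lindblad–Schlue [LS] and Yu [Yu].

In the forward direction, Lindblad [L], Hintz–Vasy [HV] and Ionescu–Pausader [IP] obtained precise asymptotics in wave gauges. Stability for slowly decaying data is due to Bieri [Bi] and Shen [Sh]; see also Luk–Oh–Warnick [LOW]. We know of no earlier construction of the global scattering map in $3+1$ dimensions.

### 1.1. Wave operators and asymptotic completeness

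For general incoming radiation, the $r^{-1}$ part of the metric at spatial infinity need not be Schwarzschildean. We therefore work with a larger class of data, in which no leading term has to be tracked. Fix
$$\tfrac12<a\le\tfrac34,\qquad b=2a-1,\qquad \beta=b/2.$$
Describe a metric by the tensor $H$ defined through
$$\mathfrak g^{\mu\nu}:=|\det g|^{1/2}g^{\mu\nu}=\eta^{\mu\nu}-H^{\mu\nu}.$$
Indices are moved with $\eta$. Then $g=\eta+\bar H+O(|H|^2)$, where $\bar H=H-\frac12(\operatorname{tr}H)\eta$.

Put $L=(1,\omega)$ on $U'$ and extend it to a symbol of order $0$. For functions on $\mathbb R_\sigma\times\mathbb S^2_\theta$, the letter $L$ means $(1,\theta)$. Define
$$H^A(t,x)=-\frac1{2\pi}\int_{\mathbb S^2}A(t-\theta\cdot x,\theta)\,d\theta .\tag{1.2}$$
If $A\in S^{-a}$ is a symmetric tensor with $A^{\mu\nu}L_\nu=0$, then $H^A$ solves the linearized Einstein equation, and its news is $\Pi A$. We call $H^A$ *admissible* if moreover
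$$H^A_{LL}=\mathcal O(s^{-1-a}\langle u\rangle)\quad\text{for } t\ge0.\tag{1.3}$$
The size of an admissible wave is measured by the seminorms of $A$ together with the constants in (1.3). Every TT tensor in $S^{-a}$ is the news of an admissible wave (Lemma 3.4).

**Theorem 1.4.**

1. *For every small admissible wave $H^A$ there is a vacuum metric on $\{t\ge0\}$ with*
$$H=H^A+\mathcal O\big(s^{-1-\beta}\langle u_-\rangle^{1/2}\big).\tag{1.4}$$
*It is unique up to an isometry defined on a neighborhood $\{t\ge T_1+r/2\}$ of null and timelike infinity.*
2. *Let $(\gamma,k)$ be vacuum initial data on $\mathbb R^3$ with $(\gamma-dx^2,k)$ small in $S^{-a}\times S^{-1-a}$. Then the future of a suitable Cauchy surface of their maximal development is isometric to $\{t\ge0\}$, equipped with a metric of the form (1.4) for some small admissible wave $H^A$.*

The condition $a>\frac12$ is the usual threshold for a finite ADM mass and a finite radiated energy. The upper bound on $a$ does not restrict the data. No logarithmic correction appears in (1.4), either in the phase or in the amplitude. The logarithms in [L, HV] are absorbed into the coordinates, as in Blanchet's formal radiative gauge [Bl].

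We take from [LR, HV] the plan of first proving a rough conormal energy estimate and then recovering decay by integration along characteristics. Four further steps lead to a scattering theory.

* We extract a free wave from the initial data and move the Cauchy surface so that this wave is admissible. The mass is carried by outgoing Kerr–Schild terms. Then $u$ is an approximate optical function, although the metric decays only like $r^{-a}$.
* We remove the logarithm caused by the weak null structure with a zeroth order term in the gauge condition. This device is due to Hintz [H]. We let the term decay in $u$, so that it does not affect timelike infinity.
* For uniqueness, we interpolate between two solutions at a late time and solve backwards.
* We compare the two news tensors by integrating the equation over null hyperplanes. This recovers the decay which was given up by working in $S^{-a}$.

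### 1.2. Conservation laws

Put
$$e^\pm(\omega)=\int_{\mathbb R}|N^\pm|^2d\sigma,\qquad M^\pm(\omega)=\int_{\mathbb R}\Big(\tfrac18|N^\pm|^2\mp\tfrac14\nabla^A\nabla^BN^\pm_{AB}\Big)d\sigma,\qquad \mathcal K(\theta,\omega)=\frac{\Pi_\theta(\omega\otimes\omega)}{1-\theta\cdot\omega}.$$
The functions $M^\pm$ are the mass aspects at the ends of $\mathscr I^\pm$ which meet spatial infinity. They arise by integrating Bondi's evolution equation from the value $0$ at timelike infinity. We take this as their definition and do not construct Bondi coordinates.

**Theorem 1.5.** *The solutions of Theorem 1.2 satisfy*
$$\int_{\mathbb S^2}\big(e^+(\omega)-e^-(-\omega)\big)\,(1,\omega)\,d\omega=0,\tag{1.5}$$
$$\int_{\mathbb R}\big(N^+(\sigma,\theta)+N^-(\sigma,-\theta)\big)d\sigma=\frac1{8\pi}\int_{\mathbb S^2}\mathcal K(\theta,\omega)\big(e^+(\omega)-e^-(-\omega)\big)d\omega,\tag{1.6}$$
$$M^+(\omega)=M^-(-\omega).\tag{1.7}$$

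Equation (1.5) is the conservation of four-momentum; compare the mass identities in [L, HV]. Equation (1.6) is the classical form of Weinberg's soft graviton theorem [We]. Its kernel is that of the nonlinear memory [Ch, Th].

The matching law (1.7) expresses the conservation of all supermomenta. It was proposed by Strominger [St] and related to (1.6) in [HLMS]. Earlier derivations, such as [Pr, CR], assume a regularity or an asymptotic expansion of the spacetime at spatial infinity. Here it is deduced from the Einstein equation, with hypotheses only on the free data $N^-$.

### 1.3. Outline of the paper

In §§2–3 we set up the function spaces and describe the structure of the Einstein equation. The energy estimates, forward and backward in time, are proved in §4. The two parts of Theorem 1.4 are proved in §5 and §6. In §7 we express the news in terms of the Cauchy data. Theorems 1.2 and 1.5 are proved in §8.

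## 2. Function spaces and free waves

### 2.1. Analytic structure

Unless stated otherwise, we work in $t\ge0$. Outside $U$ we have $\langle u\rangle\sim s$. On $U'$ we use the coordinates $(u,r,\omega)$, so that $\partial_u=\partial_t$ and $\partial_r=L^\mu\partial_\mu$. There, the fields $Z$ and the fields $\langle u\rangle\partial_u$, $r\partial_r$, $\partial_\omega$ are linear combinations of each other with $\mathcal O(1)$ coefficients. Thus $\mathcal O$ expresses conormality on the compactification of [HV] with mass parameter zero.

Let $\mathcal Z^j$ denote operators of the form $\sum_{|I|\le j}\mathcal O(1)Z^I$. We use the standard identities
$$\partial_\mu\in\mathcal O(\langle u\rangle^{-1})\mathcal Z^1,\qquad \partial_\mu+L_\mu\partial_t\in\mathcal O(s^{-1})\mathcal Z^1,\qquad \Box\in\mathcal O(s^{-1}\langle u\rangle^{-1})\mathcal Z^2,\tag{2.1}$$
where $\Box=-\partial_t^2+\Delta$, and
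$$\Box f=-2r^{-1}\partial_r(r\partial_uf)+\mathcal O(s^{-2})\mathcal Z^2f\quad\text{on }U'.\tag{2.2}$$
By (2.1),
$$H^{\alpha\lambda}\partial_\alpha\partial_\lambda=\sum_{\alpha,\ |I|\le1}\big(\mathcal O(\langle u\rangle^{-1})H_{LL}+\mathcal O(s^{-1})H\big)\,\partial_\alpha Z^I .\tag{2.3}$$
Accordingly we put
$$[H]_j=\langle u\rangle^{-1}|H_{LL}|_j+s^{-1}|H|_j,\qquad \{\phi\}_j=|\partial\phi|_j+\langle u\rangle^{-1}|\phi|_j.$$

### 2.2. Function spaces

For $0<c\le\frac12$, remainders and forcing terms will lie in
$$\mathcal R_c=\mathcal O\big(s^{-1-c}\langle u_-\rangle^{1/2}\big),\qquad \mathcal F_c=\mathcal O\big(s^{-2-c}\langle u\rangle^{-1}\langle u_-\rangle^{1/2}\big).$$
We define two spaces of metric perturbations, the second for $\beta\le c\le b$:
$$\begin{aligned}\mathcal B_c:&\quad H=\mathcal O(s^{-c}),&&\partial H=\mathcal O(s^{-1}),&&H_{LL}=\mathcal O(s^{-1-c}\langle u\rangle),\\ \mathcal W_c:&\quad H=\mathcal O(s^{-a}),&&\partial H=\mathcal O(s^{-1}\langle u\rangle^{-a}),&&H_{LL}=\mathcal O(s^{-1-c}\langle u\rangle^{1+c-a}).\end{aligned}$$
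Then $\mathcal R_c\subset\mathcal B_c$, and $\mathcal R_c\subset\mathcal W_c\subset\mathcal B_c$ when $\beta\le c\le b$. Also $\mathcal O(s^{-2a})\subset\mathcal R_b$ and $\mathcal O(s^{-2}\langle u_-\rangle)\subset\mathcal R_{1/2}$.

**Convention.** All our spaces are Fréchet spaces. *Small* means lying in a neighborhood of $0$ which depends only on the fixed exponents. In each existence statement below, every seminorm of the constructed objects is estimated by finitely many seminorms of the data, and tends to $0$ as the data tend to $0$. Hence the statements can be composed.

### 2.3. Superpositions of plane waves

**Lemma 2.1.** *The function (1.2) solves $\Box H^A=0$ and has the following properties.*

1. *If $A\in S^p$ with $p>-1$, then $H^A=\mathcal O(s^p)$.*
2. *If $A\in S^{-a}$, then $r\partial_tH^A=A(u,\omega)+\mathcal O(s^{-a})$ on $U'$, and $\partial H^A=\mathcal O(s^{-1}\langle u\rangle^{-a})$.*
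3. *If $A\in S^{-1-p}$ with $0<p<1$, then*
$$H^A=-\chi r^{-1}\int_u^\infty A(\sigma,\omega)\,d\sigma+\mathcal O\big(s^{-1-p}+s^{-2}\langle u_-\rangle\big).$$
4. *The free wave with Cauchy data $(f_0,f_1)\in S^{-a}\times S^{-1-a}$ equals $H^A$, where*
$$A(\sigma,\theta)=\frac1{4\pi}\int_{\theta\cdot x=-\sigma}(-\theta\cdot\nabla)(f_1-\theta\cdot\nabla f_0)\,dS\ \in S^{-a}.\tag{2.4}$$
*If $f_0,f_1$ are symmetric, trace-free, divergence-free tensors on $\mathbb R^3$, then $A$ is TT.*

*Proof.* Applying $\partial_\mu$, the scaling field, or a rotation to $H^A$ amounts to applying $-L_\mu\partial_\sigma$, $\sigma\partial_\sigma$, or a rotation to $A$. After an integration by parts on $\mathbb S^2$, the boost $t\partial_i+x^i\partial_t$ corresponds to $\nabla^i_\theta-\theta^i(\sigma\partial_\sigma+2)$. These operators preserve each $S^p$, so pointwise bounds imply $\mathcal O$-bounds. We have
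$$H^A=-\frac1r\int_u^v\tilde A(\sigma)\,d\sigma,\tag{2.5}$$
where $\tilde A(\sigma)$ is the mean of $A(\sigma,\cdot)$ over the circle $\theta\cdot x=t-\sigma$. This gives (1). In case (3) it gives $H^A=\mathcal O(s^{-1}\langle u_+\rangle^{-p})$.

Apply (2.5) to $\partial_\sigma A$. By dominated convergence, $r\partial_tH^A\to A(u,\omega)$ as $r\to\infty$. Integrating (2.2) from $r=\infty$ gives the rate stated in (2). The bound on $\partial H^A$ then follows from (2.1).

In case (3) the same integration gives $r\partial_tH^A=A+\mathcal O(s^{-1}\langle u_+\rangle^{-p})$. Integrating this from $u=3r/4$ proves (3) on $U'$. Outside $U$, both $H^A$ and the leading term belong to the error.

For $C_c^\infty$ data, (2.4) is the classical translation representation [LP]. It extends by continuity, since $C_c^\infty$ is dense in $S^{-a}\times S^{-1-a}$ for the topology of $S^{-a'}\times S^{-1-a'}$, $a'<a$. For divergence-free data, $\theta^jA_{ij}$ is the integral of a tangential divergence over a plane, and so vanishes. ∎

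## 3. The gauge-fixed Einstein equation

### 3.1. Form of the equation

Let $V^\nu=(\operatorname{div}H)^\nu=\partial_\mu H^{\mu\nu}$, and set
$$P_H=\mathfrak g^{\alpha\lambda}\partial_\alpha\partial_\lambda,\qquad (\mathcal D_{\mathfrak g}\xi)^{\mu\nu}=\mathfrak g^{\mu\alpha}\partial_\alpha\xi^\nu+\mathfrak g^{\nu\alpha}\partial_\alpha\xi^\mu-\mathfrak g^{\mu\nu}\partial_\alpha\xi^\alpha,\qquad \mathcal D=\mathcal D_\eta .$$
The Landau–Lifshitz form of the Einstein tensor [MTW, §20.3] reads
$$E(H):=-2|\det g|\,\mathrm{Ein}(g)=P_HH-\mathcal D_{\mathfrak g}V+Q_{\mathfrak g}(\partial H,\partial H).\tag{3.1}$$
Here $Q_{\mathfrak g}$ is a quadratic form depending smoothly on $\mathfrak g$. At $\mathfrak g=\eta$ it is the sum of
$$\tfrac12\partial^\mu H^{\alpha\lambda}\partial^\nu H_{\alpha\lambda}-\tfrac14\partial^\mu(\operatorname{tr}H)\,\partial^\nu(\operatorname{tr}H)$$
and of terms in which a derivative is contracted with the other derivative or with an index of $H$.

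A symmetric tensor $Y$ with $YL=0$, where $L=(1,\omega)$, has the form
$$Y=\Pi_\omega Y+L\otimes\zeta+\zeta\otimes L-(L\cdot\zeta)\eta.\tag{3.2}$$
For such $Y$ it follows that
$$Q_\eta(L\otimes Y,L\otimes Y)=\tfrac12|\Pi_\omega Y|^2\,L\otimes L.\tag{3.3}$$

The linearization of $E$ at $0$ is $E'(H)=\Box H-\mathcal D\operatorname{div}H$. It is divergence-free and annihilates $\mathcal D\xi$, the trace reverse of $\mathcal L_\xi\eta$.

To impose a gauge condition $V=V_0$, we solve the wave equation
$$E(H;V_0):=P_HH-\mathcal D_{\mathfrak g}V_0+Q_{\mathfrak g}(\partial H,\partial H)=0.$$
Then $E(H)=-\mathcal D_{\mathfrak g}\Upsilon$ for $\Upsilon=V-V_0$. The contracted Bianchi identity gives
$$|P_H\Upsilon|\le C|\partial H|\,|\partial\Upsilon|.\tag{3.4}$$

### 3.2. Leading order structure at null infinity

From now on, $Y=r\partial_tH$ and $\Pi=\Pi_\omega$.

**Lemma 3.1.** *Let $\beta\le c\le b$ and $\lambda\ge0$. Suppose that $\sup|H|$ is small and that $V=\mathcal O(s^{-1-a})$. Suppose that $H$ satisfies the bounds defining $\mathcal W_c$, with the second one relaxed to $\partial H=\mathcal O(s^{-1+\lambda}\langle u\rangle^{-a})$. Then*
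$$E(H)=E'(H)+\tfrac12\chi r^{-2}|\Pi Y|^2L\otimes L+\mathcal O\big(s^{-2-c+2\lambda}\langle u\rangle^{-1}\big).$$

*Proof.* By (2.3), $P_HH-\Box H=\mathcal O(s^{-2-c+\lambda}\langle u\rangle^{c-2a})$, and $c-2a\le-1$. The terms $H\,\partial V$ are $\mathcal O(s^{-2-b}\langle u\rangle^{-1})$.

On $U'$ we have $\partial H=-r^{-1}L\otimes Y+\mathcal O(s^{-1-a})$. The bound on $V$ therefore gives $YL=\mathcal O(s^{-a})$. By (3.3),
$$Q_{\mathfrak g}(\partial H,\partial H)=\tfrac12r^{-2}|\Pi Y|^2L\otimes L+\mathcal O(s^{-2-a+2\lambda}\langle u\rangle^{-a}),$$
and $s^{-2-a}\langle u\rangle^{-a}\lesssim s^{-2-b}\langle u\rangle^{-1}$. Outside $U$, the whole term $Q_{\mathfrak g}$ belongs to the error. ∎

**Definition 3.2.** A *radiating solution* with exponent $c\in(\beta,b)$ is a small $H\in\mathcal W_c$ such that $E(H)=0$ and $\operatorname{div}H$ is small in $\mathcal O(s^{-1-a})$.

**Lemma 3.3.**

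1. *A radiating solution has a news tensor $N=\lim_{r\to\infty}\Pi Y\in S^{-a}$, and*
$$\Theta:=-E'(H)=\tfrac12\chi r^{-2}|N|^2L\otimes L+\mathcal O(s^{-2-c}\langle u\rangle^{-1}).\tag{3.5}$$
2. *For any TT tensor $N\in S^{-a}$ put*
$$H_2=\chi r^{-2}p\,\eta,\qquad p(u,\omega)=-\tfrac14\int_0^u\!\int_{u'}^\infty|N|^2\,d\sigma\,du'.$$
*Then $H_2\in\mathcal R_b$, $\operatorname{div}H_2=\mathcal O(s^{-2})$, and $E'(H_2)+\frac12\chi r^{-2}|N|^2L\otimes L\in\mathcal F_b$.*

*Proof.* (1) Apply $\Pi$ to the identity of Lemma 3.1. It annihilates $L\otimes L$. Moreover $\Pi\mathcal DV$ involves only angular derivatives of $V$, so it is $\mathcal O(s^{-2-a})$. By (2.2), on $U'$,
$$\partial_r\Pi Y=\mathcal O(s^{-1-a}+s^{-1-c}\langle u\rangle^{-1}).$$
Hence $\Pi Y=N+\mathcal O(s^{-a}+s^{-c}\langle u\rangle^{-1})$, and $N\in S^{-a}$ because $Y=\mathcal O(\langle u\rangle^{-a})$. Substituting this into Lemma 3.1 gives (3.5).

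(2) We have $p=\mathcal O(\langle u\rangle^{1-b}\langle u_-\rangle^b)$ and $\partial_up=\mathcal O(1)$, which gives the first two claims. By (2.1), $\Box H_2\in\mathcal F_b$ and
$$\mathcal D\operatorname{div}H_2-2\chi r^{-2}(\partial_u^2p)\,L\otimes L\in\mathcal F_b .$$
Since $\partial_u^2p=\frac14|N|^2$, the last claim follows. ∎

### 3.3. Admissible waves and supertranslations

**Lemma 3.4.** *Let $N\in S^{-a}$ be TT. There is $q\in S^{-a}$ such that $A=N-qL\otimes L$ defines an admissible wave, and*
$$H^A=H^N+\mathcal D\xi,\qquad \xi=\mathcal O(s^{1-a}),\quad \partial\xi=\mathcal O(s^{-a}).$$
*If $N\in\mathcal N_\delta$, one can choose $q$ so that in addition $\xi=\mathcal O(s^{-\delta})$ in $u\ge0$.*

*Proof.* Let $B$ be TT with $\partial_\sigma^2B=N$, and write $B_*=\nabla^A\nabla^BB_{AB}$. Evaluate all functions at $\sigma=t-\theta\cdot x$. The Hessian of $\sigma$ on $\mathbb S^2$ is pure trace. Integrating total divergences over $\mathbb S^2$ therefore gives
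$$\int\big(B_*+2\nabla^A\sigma\,\partial_\sigma\nabla^BB_{AB}+N(\nabla\sigma,\nabla\sigma)\big)d\theta=0=\int\big(B_*+\nabla^A\sigma\,\partial_\sigma\nabla^BB_{AB}\big)d\theta .$$
Since $N(\nabla\sigma,\nabla\sigma)=N(x,x)$ and $z\cdot(1,\theta)=-\sigma$, we conclude that
$$z_\mu z_\nu(H^A)^{\mu\nu}=H^{B_*-\sigma^2q}.\tag{3.6}$$
Because $z=tL+\mathcal O(\langle u\rangle)$, condition (1.3) holds as soon as (3.6) is $\mathcal O(s^{1-a}\langle u\rangle)$.

In general, take $B=\sigma^2\int_0^1(1-y)N(y\sigma,\theta)\,dy$ and $q=\sigma^{-2}B_*$. Then $q\in S^{-a}$ because $a<1$, and (3.6) vanishes.

For $N\in\mathcal N_\delta$, take instead $B=-\int_0^\sigma\int_{\sigma'}^\infty N$. Let $q$ be $\sigma^{-2}B_*$ times a cutoff which is $0$ for $\sigma\le\frac12$ and $1$ for $\sigma\ge1$. Then $q\in S^{-1-\delta}$, and $B_*-\sigma^2q\in S^1$ is supported in $\sigma\le1$. By (2.5), the expression (3.6) is $\mathcal O(s^{-1}\langle u_-\rangle^2)$, which suffices.

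Finally, $H^A=H^N+\mathcal D\xi$ for $\xi=\frac12H^{q_1L}$, where $\partial_\sigma q_1=q$. Take $q_1=\int_0^\sigma q$ in the first case and $q_1=-\int_\sigma^\infty q$ in the second. The bounds follow from Lemma 2.1 and (2.5). ∎

For $f\in C^\infty(\mathbb S^2)$ put $A_f(\sigma,\theta)=A(\sigma-f(\theta),\theta)$.

**Lemma 3.5.** *Let $0<c\le\beta$. Suppose that $H-H^A-\mathcal D\xi\in\mathcal R_c$, where $A\in S^{-a}$ and*
$$\xi=\mathcal O(s^{1-a}),\qquad \partial\xi=\mathcal O(s^{-a}),\qquad -L\cdot\xi|_{u=0}=f(\omega)+\mathcal O(s^{-c})\ \text{ for }r\geq1.$$
*Suppose that all these quantities are small. Then there is a diffeomorphism $\Psi$ of $\{t\ge0\}$, equal to the identity near $t=0$ and with $\Psi-\mathrm{id}=\mathcal O(s^{1-a})$, such that $\Psi_*g$ is described by a tensor in $H^{A_f}+\mathcal R_c$. If $H^A$ is admissible, so is $H^{A_f}$.*

*Proof.* Multiply $\xi$ by a symbol of order $0$ which vanishes near $t=0$ and equals $1$ for $t\ge\langle r\rangle/4$. This changes $\mathcal D\xi$ by an element of $\mathcal R_\beta$. Put $\Psi=\mathrm{id}+\xi$. It is a diffeomorphism because $\partial\xi$ is small.

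Integrating $\partial_u(L\cdot\xi)=\mathcal O(s^{-a})$ from $u=0$, we find on $U$
$$u\circ\Psi=u+f(\omega)+\mathcal O(s^{-c}+\langle u\rangle s^{-a}),\qquad (\log r,\omega)\circ\Psi=(\log r,\omega)+\mathcal O(s^{-a}).$$
Thus in the coordinates $(\operatorname{arsinh}u,\log r,\omega)$, the map $\Psi-\mathrm{id}$ is $C^1$-small and has bounded derivatives of all orders. Outside $U$, $\xi$ is a symbol. So $\Psi$ and $\Psi^{-1}$ preserve the classes $\mathcal O(w)$ for our weights.

Since $A_f-A\in S^{-1-a}$, Lemma 2.1(3) gives
$$H^{A_f}=H^A-\chi r^{-1}\int_{u-f}^uA\,d\sigma+\mathcal O(s^{-1-a}+s^{-2}\langle u_-\rangle).\tag{3.7}$$
This proves the last assertion. By Lemma 2.1(2) and the mean value theorem, on $U$ and modulo $\mathcal O(s^{-1-c})$,
$$H^{A_f}\circ\Psi\equiv H^{A_f}(u+f,r,\omega)\equiv H^{A_f}+r^{-1}\int_{u-f}^uA\,d\sigma.$$
Outside $U$, both $H^{A_f}\circ\Psi-H^{A_f}$ and the integral term in (3.7) are $\mathcal O(s^{-2a})$. Hence $H^{A_f}\circ\Psi-H^A\in\mathcal R_c$. Products of two of the quantities $H$, $H^{A_f}$, $\partial\xi$ lie in $\mathcal R_b$. Therefore $g-\Psi^*(\eta+\bar H^{A_f})\in\mathcal R_c$, and we apply $\Psi_*$. ∎

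## 4. Global energy estimates

Let $\vartheta=2+2t+r\sim s$. We use two weights:
$$W_\uparrow=\vartheta^{-2\mu}(1+u_-)^{1+2b},\qquad W_\downarrow=\vartheta^{2c}(1+u_+)^{1+2\kappa},\qquad \mu,c,\kappa\in(0,\tfrac12).$$
The first, a variant of the weight in [LR], is used forward in time. It is applied on slabs $0\le t\le T$ to functions which are $\mathcal O(\langle r\rangle^{-1-b})$ there. The second is used backward in time, on slabs $t\ge\tau\ge0$, for functions with bounded support. For either weight $W$ put
$$\|\psi\|^2=\sup_t\int W|\partial\psi|^2dx+\iint s^{-1}W\{\psi\}_0^2\,dx\,dt,\qquad \|F\|_*^2=\iint sW|F|^2dx\,dt.$$
Let $\|\psi\|_{\rm in}$ be $\|W^{1/2}\partial\psi(0)\|_{L^2}$ in the forward case and $0$ in the backward case. A subscript $j$ denotes the sum of the norms of $Z^I\psi$ over $|I|\le j$. The weighted Klainerman–Sobolev inequality (cf. [LR]) reads
$$s\langle u\rangle^{1/2}W^{1/2}|\partial\psi|_{j-3}\lesssim\|\psi\|_j.\tag{4.1}$$
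It holds for both weights, since it is proved on regions where $s$ and $\langle u\rangle$ are comparable to constants.

**Lemma 4.1.** *There is $\epsilon_0>0$, depending on $W$, with the following property. If*
$$|\partial H|+[H]_0\le\epsilon_0s^{-1},\qquad |P_H\psi|\le\epsilon_0s^{-1}\{\psi\}_0+F,$$
*then $\|\psi\|\lesssim\|\psi\|_{\rm in}+\|F\|_*$.*

*Proof.* We first prove the Hardy inequality
$$\iint s^{-1}W\langle u\rangle^{-2}|\psi|^2\lesssim\iint s^{-1}W|\partial\psi|^2.\tag{4.2}$$
Put $m=\vartheta^{-1}W/(1+|u|)$. For $W_\uparrow$ we have $\omega\cdot\nabla(r^2m)\ge2b\,r^2m/(1+|u|)$. A radial integration by parts at fixed $t$ gives (4.2).

For $W_\downarrow$, the inequality $\operatorname{div}_x(xr^{-2}\vartheta^{2c-1})\ge2c\,r^{-2}\vartheta^{2c-1}$ first shows that $\iint\vartheta^{2c-3}|\psi|^2$ is bounded by the right side of (4.2). Next let
$$X=\partial_t+\frac{x\cdot\nabla}{2\max(1+t,r)},$$
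so that $Xu\ge\frac12$. In $u>0$ we have $\operatorname{div}X=\frac3{2(1+t)}$ and $X\vartheta\le\vartheta/(1+t)$. Hence $\operatorname{div}(mX)\ge\kappa m/(1+u)$ there. In $u<0$,
$$\operatorname{div}(mX)\ge\frac m{2(1+|u|)}-\frac{Cm}\vartheta\ge\frac m{4(1+|u|)}-C^2\vartheta^{2c-3}.$$
Since $\iint\operatorname{div}(m|\psi|^2X)\le0$, the Cauchy–Schwarz inequality yields (4.2).

Now consider the current $J^\alpha=\delta^\alpha_0\,\mathfrak g(d\psi,d\psi)-2\mathfrak g^{\alpha\lambda}\partial_\lambda\psi\,\partial_t\psi$. It satisfies
$$J^0\sim|\partial\psi|^2,\qquad J^\alpha\partial_\alpha\vartheta\sim|\partial\psi|^2,\qquad \partial_\alpha J^\alpha=-2P_H\psi\,\partial_t\psi+O(|\partial H||\partial\psi|^2).$$
The covector $\alpha=d\psi-\partial_t\psi\,du$ is spatial, so
$$J^\lambda\partial_\lambda u=\mathfrak g(\alpha,\alpha)-\mathfrak g(du,du)|\partial_t\psi|^2\ge-C\langle u\rangle[H]_0|\partial\psi|^2.$$
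The weight $W_\uparrow$ decreases in both $\vartheta$ and $u$, and $W_\downarrow$ increases in both. With the upper sign for $W_\uparrow$ and the lower sign for $W_\downarrow$, we get
$$\pm\partial_\alpha(WJ^\alpha)+C^{-1}s^{-1}W|\partial\psi|^2\le C\epsilon_0s^{-1}W\{\psi\}_0^2+2WF|\partial\psi|.$$
Integrate this inequality and use (4.2) to absorb the first term on the right. ∎

We next consider equations of the form
$$P_{H_0+\phi}\,\phi=F+a_0\phi+a_1\partial\phi+a_2(\partial\phi,\partial\phi),\qquad H_0\in\mathcal B_{c_0},\quad c_0>0.\tag{4.3}$$
The coefficients $a_i=a_i(z,\phi)$, and all their $\phi$-derivatives, are assumed to be $\mathcal O(s^{-1}\langle u\rangle^{-1})$, $\mathcal O(s^{-1})$ and $\mathcal O(1)$ for $i=0,1,2$ respectively.

**Proposition 4.2.** *There is $\epsilon_1>0$, independent of $j$, with the following property. Suppose that $\phi$ solves (4.3) and that*
$$\sum_{i\le1}\big(\langle u\rangle|\partial_\phi^ia_0|+|\partial_\phi^ia_1|\big)+|\partial H_0|+[H_0]_0+\{\phi\}_1\le\epsilon_1s^{-1}.\tag{4.4}$$
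*Suppose also that for $n=\lfloor(j+1)/2\rfloor$ and some constant $M$,*
$$\{\phi\}_n\le Ms^{-1},\qquad[\phi]_n\le Ms^{-1-c_0}.\tag{4.5}$$
*Then $\|\phi\|_j\le C_j(\|\phi\|_{{\rm in},j}+\|F\|_{*,j})$. The constant $C_j$ depends on $M$ and on finitely many seminorms of $H_0$ and the $a_i$, but not on the slab.*

*Proof.* Let $H=H_0+\phi$ and $|I|=j$. Each $[\Box,Z]$ is a constant multiple of $\Box$. By (2.3), $P_HZ^I\phi$ is therefore the sum of $Z^I$ applied to the right side of (4.3), of lower order derivatives of that right side, and of commutator terms. The latter are bounded by
$$[H]_{j_1}|\partial\phi|_{j_2},\qquad j_1,j_2\le j,\quad j_1+j_2\le j+1.$$
If the first factor comes from $H_0$, or if $j_1\le n$, such a term is $\lesssim s^{-1-c_0}|\partial\phi|_j$. Otherwise $j_2\le n$, and it is $\lesssim s^{-1}\langle u\rangle^{-1}|\phi|_{j_1}$. In each term coming from the right side of (4.3), at most one factor $\phi$ carries more than $n$ vector fields.

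The remaining terms of order $j$ are those in which all of $Z^I$ falls on a single factor $\phi$. Their number does not depend on $I$, and their coefficients are controlled by (4.4). Thus
$$|P_HZ^I\phi|\le C\epsilon_1s^{-1}\{Z^I\phi\}_0+C_j\big(s^{-1-c_0}|\partial\phi|_j+s^{-1}\{\phi\}_{j-1}+|F|_j\big),$$
with $C$ independent of $j$. Apply Lemma 4.1 to each $Z^I\phi$ on subslabs. The first term in parentheses contributes $\int(1+t)^{-1-2c_0}\int W|\partial\phi|_j^2\,dx\,dt$, which is handled by Gronwall's inequality. The second is controlled by $\|\phi\|_{j-1}$. Induction on $j$ completes the proof. ∎

## 5. Solving from infinity

### 5.1. Existence

**Proposition 5.1.** *Let $0<c<c_1\le\frac12$, and let $H_0\in\mathcal B_c$ and $F\in\mathcal F_{c_1}$ be small. Then*
$$E(H_0+\phi;\operatorname{div}H_0)=E(H_0)+F\tag{5.1}$$
*has a solution $\phi\in\mathcal R_c$ with the following properties.*

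1. *Each seminorm of $\phi$ is bounded by a seminorm of $F$, times a constant depending on finitely many seminorms of $H_0$ and $F$.*
2. *If $F=0$ for $s\ge T$, then $\phi=0$ for $t\ge T$.*
3. *If $F=-E(H_0)$, then $\operatorname{div}\phi=0$ and $E(H_0+\phi)=0$.*

*Similarly, $\Box\phi=F$ has a solution in $\mathcal R_c$, which is divergence-free if $F$ is.*

*Proof.* Equation (5.1) has the form (4.3), with $a_0,a_1$ small. Use $W_\downarrow$ with $\kappa<c_1-c$. The norms $\|F\|_{*,j}$ are bounded by seminorms of $F$, because
$$\iint s^{-1-2(c_1-c)}\langle u\rangle^{-1+2\kappa}\,dr\,dt<\infty.$$

Assume first that $F$ has bounded support, and solve backwards from zero data. Integrating (4.1) along $\partial_t$ from $t=\infty$ gives
$$|\phi|_{j-3}\lesssim\|\phi\|_j\,s^{-1-c}\langle u_-\rangle^{1/2},\qquad\text{hence}\qquad\{\phi\}_{j-3}+[\phi]_{j-3}\lesssim\|\phi\|_j\,s^{-1-c}.$$
So smallness of $\|\phi\|_9$ implies (4.4) and (4.5) for $j=9$. Proposition 4.2 and a continuity argument give a solution on all of $t\ge0$. For $j\ge10$, condition (4.5) follows from the bound on $\|\phi\|_{j-1}$, and we proceed by induction. The bounds do not depend on the support of $F$.

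Let $\chi_T$ be a smooth function of $s/T$ which is $0$ for $s\le T$ and $1$ for $s\ge2T$. For general $F$, solve with $(1-\chi_T)F$ and take a subsequence which converges locally in $C^\infty$.

If $F=-E(H_0)$, then $\Upsilon=\operatorname{div}\phi\in\mathcal R_c$ satisfies (3.4). The commutators $[P_H,\chi_T]\Upsilon$ are bounded in $\mathcal F_c$ and supported in $s\ge T$. Apply Lemma 4.1 to $(1-\chi_T)\Upsilon$, with both exponents in $W_\downarrow$ equal to $c/3$. Letting $T\to\infty$ gives $\Upsilon=0$. The statements about $\Box$ follow in the same way. ∎

**Corollary 5.2.** *Let $\beta<c<b$, and let $H^A$ be a small admissible wave. Then there is a radiating solution $H\in H^A+\mathcal R_c$ with news $N=\Pi A$.*

*Proof.* Let $H_0=H^A+H_2\in\mathcal W_b$. By Lemmas 2.1(2), 3.1 and 3.3(2), we have $E(H_0)\in\mathcal F_b$. Apply Proposition 5.1(3). The solution satisfies $\operatorname{div}H=\operatorname{div}H_2=\mathcal O(s^{-2})$. ∎

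### 5.2. Uniqueness

We use the theorem of Choquet-Bruhat and Geroch [CBG]: every globally hyperbolic vacuum development of given data embeds isometrically into the maximal one. Recall also that $\Phi^*g'=g$ implies
$$\partial_\mu\partial_\nu\Phi^\lambda=\Gamma^\alpha_{\mu\nu}\partial_\alpha\Phi^\lambda-(\Gamma'^\lambda_{\alpha\rho}\circ\Phi)\,\partial_\mu\Phi^\alpha\partial_\nu\Phi^\rho.\tag{5.2}$$

**Proposition 5.3.** *Let $g$ be a vacuum metric with $H\in\mathcal B_c$ small and $\partial H=\mathcal O(s^{-1}\langle u\rangle^{-1/2})$. Let $g'$ be any vacuum metric with $g'-g\in\mathcal R_c$. Then for large $T_1$ there is an embedding*
$$\Phi\colon D=\{t\ge T_1+r/2\}\to\{t\ge T_1/2\}$$
*such that $\Phi^*g'=g$, $|d\Phi-I|\le Cs^{-1/2}\le\frac1{100}$, and $\Phi(t,0)-(t,0)\to0$ as $t\to\infty$.*

*Proof. Step 1: interpolation.* For $\psi\in\mathcal R_c$, formulas (2.1), (2.3) and (3.1) give
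$$E(H+\psi)+\mathcal D_{\mathfrak g}\operatorname{div}\psi\in\mathcal F_c\quad\text{for large }s.\tag{5.3}$$
Let $\psi=H'-H$. Since $g'$ is vacuum, $\mathcal D_{\mathfrak g}\operatorname{div}\psi\in\mathcal F_c$. It follows that $\mathcal D_{\mathfrak g}\operatorname{div}(\chi_T\psi)$ is bounded in $\mathcal F_c$, uniformly in $T$.

Put $H_T=H+\chi_T\psi$. By (5.3) again, $E(H_T)$ is bounded in $\mathcal F_c$. It is supported in $T\le s\le2T$. Fix $c_2<c_1<c$. As $T\to\infty$, we have $H_T\to H$ in $\mathcal B_{c_2}$ and $E(H_T)\to0$ in $\mathcal F_{c_1}$.

Proposition 5.1 now gives vacuum metrics $g_T$ on $t\ge0$ with three properties: $g_T=g'$ for $t\ge2T$; the differences $g_T-g'$ are bounded in $\mathcal R_{c_2}$; and $g_T\to g$ locally in $C^\infty$.

*Step 2: compactness.* Fix $T_1$ large. For large $T$, both $(\{t>T_1/4\},g')$ and $(\{t>0\},g_T)$ are developments of the data on $t=2T$. Let $\Phi_T$ embed the second into the maximal extension of the first. Then $\Phi_T=\mathrm{id}$ for $t\ge2T$. We estimate $\zeta=\Phi_T-\mathrm{id}$ by continuity, downwards from $t=2T$, with constants independent of $T$ and $T_1$.

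On the axis $x=0$, as long as $|\zeta|$ and $|d\zeta|$ are at most $1$, (5.2) gives
$$|\partial_td\zeta|\lesssim t^{-2-c_2}+t^{-3/2}|d\zeta|+t^{-5/2}|\zeta|.$$
Hence $|d\zeta|\lesssim t^{-1-c_2}$ and $|\zeta|\lesssim t^{-c_2}$ on the axis for $t\ge T_1$.

Now assume that on $D\cap\{t\ge\tau\}$ the map $\Phi_T$ takes values in the coordinate region and $|d\zeta|\le\frac1{100}$. Integration from the axis gives $|\zeta|\le1+r/100$. So $t\circ\Phi_T\ge t/2$ and $s\circ\Phi_T\sim s$. Moreover $\partial_t(u\circ\Phi_T)\ge\frac12$. The Christoffel symbols of both metrics are $O(s^{-1}\langle u\rangle^{-1/2})$. Integrating (5.2) along $\partial_t$ therefore gives $|d\zeta|\le Cs^{-1/2}$. For large $T_1$ this improves the assumption, so the estimates hold on all of $D$.

By (5.2), all derivatives of $\Phi_T$ are locally bounded, uniformly in $T$. A subsequence converges to the required map $\Phi$. It is injective because $D$ is convex. ∎

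Corollary 5.2 and Proposition 5.3 prove Theorem 1.4(1).

## 6. Asymptotic completeness

### 6.1. Choice of the Cauchy surface

Let $\mathcal E=S^{-1-b}\times S^{-2-b}$, a space of pairs of symmetric tensors on $\mathbb R^3$. With $h=\bar H$, the linearized data of $H$ are
$$\mathbf dH=\big(h_{ij},\ \tfrac12(\partial_th_{ij}-\partial_ih_{0j}-\partial_jh_{0i})\big)\big|_{t=0}.$$
If $H\in S^{-a}$ near $t=0$, the true data satisfy $(\gamma-dx^2,k)\in\mathbf dH+\mathcal E$, since $2a=1+b$. We call
$$\mathbf d\mathcal D\xi=(\partial_i\xi_j+\partial_j\xi_i,\ -\partial_i\partial_j\xi_0),\qquad\xi\in S^{1-a}(\mathbb R^3),$$
*pure gauge data*. The linearized constraint operator is
$$\mathcal C(h,k)=(\partial_i\partial_jh_{ij}-\Delta\operatorname{tr}h,\ \partial_jk_{ij}-\partial_i\operatorname{tr}k).$$
Up to constant factors, $\int\mathcal C(\gamma-dx^2,k)\,dx$ is the ADM four-momentum. It is unchanged by adding pure gauge data or elements of $\mathcal E$.

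Throughout this section, $(\gamma,k)$ are small data as in Theorem 1.4(2).

**Lemma 6.1.** *The data have a development $g_\Omega$ on $\Omega=\{|t|<\langle r\rangle/2\}$ with $g_\Omega-\eta\in S^{-a}(\Omega)$.*

*Proof.* This is a version of the boost theorem [COM]. Solve in the gauge $V=0$ on the domain of dependence of each ball $|x-x_0|\le\frac34\langle x_0\rangle$. After rescaling by $\langle x_0\rangle$, the data have size $O(\langle x_0\rangle^{-a})$ in every Sobolev norm. Small data local existence and propagation of regularity give the same bounds for the solution. The solutions agree on overlaps by uniqueness. ∎

We also need perturbations which carry the ADM momentum. For a future unit timelike vector $T$ put
$$r_T=\big(z\cdot z+(T\cdot z)^2\big)^{1/2},\qquad u_T=-T\cdot z-r_T.$$
The metric $\eta+2mr_T^{-1}du_T^2$ is the Schwarzschild metric with four-momentum $mT$. As it is linear in $m$, the trace-free tensor $2r_T^{-1}du_T^2$ solves the linearized equation.

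Fix four linearly independent vectors $T_i$ with speeds at most $\frac1{10}$. For $P=\sum m_iT_i$, let $H_P$ be $\sum2m_ir_{T_i}^{-1}du_{T_i}^2$ multiplied by a symbol of order $0$ which vanishes for $r\le(1+t)/4$ and equals $1$ for $r\ge(1+t)/3$. Then
$$H_P\in S^{-1},\qquad (H_P)_{LL}=\mathcal O(s^{-2}\langle u\rangle),\qquad E'(H_P)\in S^{-3}\ \text{ is supported in } r\le(1+t)/3.\tag{6.1}$$
The second property holds because $u_T$ vanishes on the cone $u=0$.

**Lemma 6.2.** *There are an admissible wave $H^A$, a vector $P$, and a Cauchy surface $\iota\colon\mathbb R^3\to\Omega$ with $\iota(x)-(0,x)\in S^{1-a}$, whose induced data satisfy*
$$(\gamma'-dx^2,k')\in\mathbf d(H^A+H_P)+\mathcal E .$$
*Moreover, $(\gamma',k')-(\gamma,k)$ is pure gauge modulo $\mathcal E$.*

*Proof.* The constraint equations give $\mathcal C(\gamma-dx^2,k)\in S^{-3-b}$. Let $P$ be the ADM four-momentum. Then
$$(\rho,\mathbf j)=\mathcal C\big((\gamma-dx^2,k)-\mathbf dH_P\big)\in S^{-3-b}$$
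has integral zero. Hence $\Delta^{-1}\rho$ and $X=\Delta^{-1}\mathbf j$ lie in $S^{-1-b}$. The pair
$$\big(-\tfrac12(\Delta^{-1}\rho)\,dx^2,\ \ \partial_iX_j+\partial_jX_i-\tfrac12(\operatorname{div}X)\,dx^2\big)\in\mathcal E$$
is mapped to $(\rho,\mathbf j)$ by $\mathcal C$. Subtracting it as well, we are left with an element of $\ker\mathcal C$ in $S^{-a}\times S^{-1-a}$.

In Fourier variables, the equation $\mathcal C=0$ says that the transverse parts of both tensors are trace-free and that the mixed part of the second one vanishes. The corresponding projections are products of Riesz transforms, which preserve $S^{-p}$ for $0<p<3$. So our element of $\ker\mathcal C$ is the sum of a trace-free, divergence-free pair and of pure gauge data. The gauge vector is found by integrating its derivatives, which are given by Riesz transforms.

By Lemma 2.1(4), the first summand equals $\mathbf dH^N$ for a TT tensor $N\in S^{-a}$. Lemma 3.4 then gives an admissible $H^A$ and $\xi\in S^{1-a}(\mathbb R^3)$ with
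$$(\gamma-dx^2,k)\in\mathbf d(H^A+H_P+\mathcal D\xi)+\mathcal E.$$
Put $\iota(x)=(0,x)-\xi(x)$. The pullback of $g_\Omega$ under $z\mapsto z-\xi(x)$ lies in $g_\Omega-\mathcal L_\xi\eta+S^{-2a}$ near $t=0$. This proves both claims. ∎

### 6.2. Global existence

**Proposition 6.3.** *Let $\beta<c<b$. The future development of $(\gamma',k')$ is a radiating solution with exponent $c$.*

*Proof.* Let $\mu=\min(b/12,(b-c)/3)$ and $H_0=H^A+H_P\in\mathcal W_b$. We seek $H=H_0+\phi$ in the gauge
$$\operatorname{div}\phi=wL,\qquad w=-\nu\chi r^{-1}\langle u\rangle^{-1/4}\phi^{00}.\tag{6.2}$$
Thus we solve $E(H;\operatorname{div}H_0+wL)=0$. This equation has the form (4.3) with $F=-E(H_0)$. We fix $\nu>0$ so small that the terms containing $w$ contribute at most $\epsilon_1/2$ to (4.4), for the weight $W_\uparrow$. By Lemma 3.1 and (6.1),
$$F=\mathcal O(s^{-2}\langle u\rangle^{-1}\langle u_-\rangle^{-b}),$$
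so all the norms $\|F\|_{*,j}$ are finite.

At $t=0$ we take the components $g_{0\alpha}$ from the metric described by $H_0$. The data $(\gamma',k')$ determine $g_{ij}$ and $\partial_tg_{ij}$, and (6.2) determines $\partial_tg_{0\alpha}$. By Lemma 6.2, $(\phi,\partial_t\phi)|_{t=0}\in S^{-1-b}\times S^{-2-b}$. The equation propagates this decay on bounded time intervals, and all the norms $\|\phi\|_{{\rm in},j}$ are finite. As usual, the constraint equations and (3.4) imply that (6.2) and $E(H)=0$ hold as long as the solution exists.

We claim that bounds on the norms $\|\phi\|_j$ on a slab imply
$$\phi=\mathcal O(s^{-1}\langle u\rangle^{1/4}),\qquad\phi_{LL}=\mathcal O(s^{-1-b+3\mu}\langle u\rangle^{1/2}).\tag{6.3}$$
More precisely, the three steps below lose a fixed number $\ell$ of derivatives, and their constants do not depend on the slab. If $\|\phi\|_j$ and the relevant seminorms of the data are at most $\epsilon\le1$, then (6.3) holds up to order $j-\ell$ with constants $C_j\epsilon$.

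*Step 1: decay with a small loss.* Integrating (4.1) radially from infinity at fixed $t$ gives
$$\phi=\mathcal O(s^{-1+\mu}\langle u_+\rangle^{1/2}\langle u_-\rangle^{-b}).$$
Hence $|\partial H|_j+[H]_j\lesssim s^{-1+\mu}\langle u\rangle^{-1/2}\langle u_-\rangle^{-b/2}$, and the equation yields
$$\Box\phi=\mathcal O(s^{-2+2\mu}\langle u\rangle^{-1}\langle u_-\rangle^{-b})+\mathcal O(s^{-1}\langle u\rangle^{-5/4})\mathcal Z^1\phi.\tag{6.4}$$

We use the following estimate, for $p>0$ and Cauchy data in $S^{-1-b}\times S^{-2-b}$:
$$|\Box f|\lesssim s^{-2+2\mu}\langle u\rangle^{-1}\langle u_+\rangle^p\langle u_-\rangle^{-b}\quad\Longrightarrow\quad|f|\lesssim s^{-1+2\mu}\langle u_+\rangle^p\langle u_-\rangle^{-b}.$$
Indeed, the free part is $O(s^{-1}\langle u\rangle^{-b})$ by Kirchhoff's formula. By positivity of the fundamental solution, the rest is bounded by the solution with a radial source, and hence by
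$$\frac Cr\int_{|u|}^v\langle v'\rangle^{-1+2\mu}dv'\int_{-\infty}^u\langle u'\rangle^{-1}\langle u'_+\rangle^p\langle u'_-\rangle^{-b}du'.$$
The first integral is $\lesssim rs^{-1+2\mu}$, which proves the estimate.

Apply it to $Z^I\phi$ and (6.4) twice, first with $p=\frac14$ and then with $p=\mu$. We obtain
$$\phi=\mathcal O(s^{-1+3\mu}\langle u_-\rangle^{-b}).\tag{6.5}$$

*Step 2: the long range component.* By (6.2), (2.1) and (6.5), we have $\partial\phi_{LL}=\mathcal O(s^{-2+3\mu}\langle u_-\rangle^{-b})$. Radial integration at fixed $t$ gives
$$\phi_{LL}=\mathcal O(s^{-1-b+3\mu}+s^{-2+3\mu}\langle u_+\rangle).$$
Since $b\le\frac12$, this implies the second bound in (6.3).

*Step 3: sharp decay.* Outside $U$, the first bound in (6.3) follows from (6.5). On $U$, apply Lemma 3.1 with $\lambda=3\mu$ and with $b-3\mu$ in place of $c$. There
$$E'(H)=\Box\phi-\mathcal D(wL),\qquad \mathcal D(wL)=-2\partial_uw\,L\otimes L+\mathcal O(s^{-2})\mathcal Z^1\phi.$$
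By (2.2), the tensor $\psi=r\phi$ therefore satisfies
$$\partial_u\big(r\partial_r\psi+\nu\langle u\rangle^{-1/4}\psi^{00}L\otimes L\big)=\tfrac14|\Pi Y|^2L\otimes L+\mathcal O\big(s^{-1+3\mu}\langle u_-\rangle^{-b}+s^{-b+9\mu}\langle u\rangle^{-1}\big).$$
Integrate from $u=-r/2$, where $\psi=\mathcal O(s^{-b+3\mu})$. With $G=\frac14\int_{-r/2}^u|\Pi Y|^2du'$, this gives
$$r\partial_r\psi+\nu\langle u\rangle^{-1/4}\psi^{00}L\otimes L=G\,L\otimes L+\mathcal O\big(s^{-b+10\mu}+s^{-1+3\mu}\langle u\rangle\big).\tag{6.6}$$

We integrate (6.6) from $r=2\max(1,|u|)$, where $\psi=\mathcal O(\langle u\rangle^{3\mu})$. The equation for $\psi-\psi^{00}L\otimes L$ contains only the error term, so this tensor is $\mathcal O(\langle u\rangle^{3\mu})$. Consequently $\Pi Y=\mathcal O(\langle u\rangle^{-a})$ and $G=\mathcal O(1)$.

The $00$-component of (6.6) is now a damped equation with a bounded source. If $r\partial_ry+dy=f$ with $d>0$ independent of $r$, then $|y|$ is bounded by its initial value plus $d^{-1}\sup|f|$. Thus $|\psi^{00}|\lesssim\langle u\rangle^{1/4}$. Applying $\langle u\rangle\partial_u$ and $\partial_\omega$ adds sources of the form $\langle u\rangle^{-1/4}$ times lower derivatives of $\psi^{00}$, and these are bounded by induction. Derivatives along $r\partial_r$ are read off from the equation. This proves (6.3).

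*Conclusion.* Choose $j_0$ such that $\lfloor(j+1)/2\rfloor\le j-1-\ell$ for all $j\ge j_0$. Suppose that (4.4) and (4.5) hold on a slab, with $j=j_0$, $c_0=c$ and $M=1$. For small data, Proposition 4.2 and (6.3) improve these assumptions. Hence the solution is global. For $j>j_0$, (6.3) supplies (4.5) from the bound on $\|\phi\|_{j-1}$, and no further smallness is needed. So (6.3) holds to all orders.

Since $a\le\frac34$, we conclude that $H\in\mathcal W_c$ and $\operatorname{div}H=\mathcal O(s^{-1-a})$.

Finally, let $g$ be any metric with $|g-\eta|+s|\partial g|\le\epsilon$, for small $\epsilon$. Its slices $t=\text{const}$ are Cauchy surfaces. Along a causal geodesic the geodesic equation gives $|\frac d{dt}\log|\dot z||\le C\epsilon/\langle t\rangle$. Hence $|\dot t|\lesssim\langle t\rangle^{C\epsilon}$, and the affine parameter is unbounded. In particular, our solution is the whole future development. ∎

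### 6.3. The asymptotic free wave

**Proposition 6.4.** *Let $H$ be a radiating solution with news $N$, and let $0<c_0\le\beta$. Let $A\in S^{-a}$ satisfy $AL=0$, $\Pi A=N$, and $H^A_{LL}|_{u=0}=\mathcal O(s^{-1-c_0})$, with small seminorms. Then there are $f$ and $\Psi$ as in Lemma 3.5 such that $\Psi_*g$ is described by a tensor in $H^{A_f}+\mathcal R_{c_0}$.*

*Proof.* By Lemma 3.3, the divergence-free tensor $E'(H-H_2)$ lies in $\mathcal F_c$. Proposition 5.1 gives a divergence-free $\phi\in\mathcal R_\beta$ with $\Box\phi=E'(H-H_2)$. Then $K=H-H^A-H_2-\phi$ satisfies
$$E'(K)=0,\qquad K=\mathcal O(s^{-a}),\qquad\partial K=\mathcal O(s^{-1}\langle u\rangle^{-a}).$$

Let $R$ be the linearized Riemann tensor of $\bar K$. By the Bianchi identity, $\Box R=0$. Moreover $|\partial R|\lesssim s^{-1}\langle u\rangle^{-2-a}$. As $r\to\infty$ at fixed $(u,\omega)$, both $(r\partial_tK)L$ and $\Pi(r\partial_tK)$ tend to $0$, together with their $u$-derivatives. The remaining polarizations in (3.2) do not contribute to the leading term of the curvature. Hence $r\partial R\to0$ pointwise. By dominated convergence, the conserved energy $\int|\partial R|^2dx$ tends to $0$ as $t\to\infty$. Therefore $R=0$, and $K=\mathcal D\xi$ for some $\xi$.

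The second derivatives of $\xi$ are linear combinations of first derivatives of $K$. Thus $\partial^2\xi=\mathcal O(s^{-1}\langle u\rangle^{-a})$. This bound is integrable along the time axis, and its integral along an arc of the circle $t^2+r^2=\varrho^2$ is $O(\varrho^{-a})$. So $\partial\xi$ has a limit at infinity, which is antisymmetric because $K\to0$.

Subtract a Killing field so that this limit and $\xi(0)$ vanish. The same integrations, applied to $Z^I\partial\xi$ and then to $Z^I\xi$, give $\partial\xi=\mathcal O(s^{-a})$ and $\xi=\mathcal O(s^{1-a})$. On the cone $u=0$,
$$2\partial_r(L\cdot\xi)=K_{LL}=\mathcal O(s^{-1-c_0}).$$
Hence $-L\cdot\xi=f(\omega)+\mathcal O(s^{-c_0})$ there, and Lemma 3.5 applies. ∎

Theorem 1.4(2) follows from Propositions 6.3 and 6.4, with $c_0=\beta$ and with $A$ obtained from the news by Lemma 3.4.

## 7. The news in terms of the initial data

In analogy with (2.4), define
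$$N_{\rm lin}(\gamma,k)(\sigma,\theta)=\frac1{4\pi}\Pi_\theta\int_{\theta\cdot x=-\sigma}(-\theta\cdot\nabla)(2k-\theta\cdot\nabla\gamma)\,dS.$$
This vanishes on pure gauge data, for which the integrand is a sum of tangential derivatives. Since $-\theta\cdot\nabla$ acts as $\partial_\sigma$, it maps $\mathcal E$ into $\partial_\sigma S^{-b}$. In particular, elements of $\mathcal E$ contribute terms in $S^{-1-b}$ whose $\sigma$-integral is zero.

**Proposition 7.1.** *Let $H$ be a radiating solution with exponent $c$, news $N$, and data $(\gamma,k)$ at $t=0$. Put $e=\int|N|^2d\sigma$. Then $N-N_{\rm lin}(\gamma,k)\in\mathcal N_\delta$ for every $\delta<c$, and*
$$\int_{\mathbb R}\big(N-N_{\rm lin}(\gamma,k)\big)(\sigma,\theta)\,d\sigma=\frac1{8\pi}\int_{\mathbb S^2}\mathcal K(\theta,\omega)e(\omega)\,d\omega.\tag{7.1}$$
*The ADM four-momentum of $(\gamma,k)$ equals $\frac1{32\pi}\int e(\omega)(1,\omega)\,d\omega$.*

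*Proof. Step 1: an identity on null hyperplanes.* Fix $(\sigma,\theta)$ and let
$$I(t)=\frac1{4\pi}\Pi_\theta\int_{\theta\cdot x=t-\sigma}(-\theta\cdot\nabla)(\partial_t-\theta\cdot\nabla)H\,dS.$$
Then $I(0)=N_{\rm lin}(\mathbf dH)\in N_{\rm lin}(\gamma,k)+\partial_\sigma S^{-b}$.

For large $t$, the plane is parametrized by $u\le\sigma$ and an angle $\varphi$, with $dS=r\,du\,d\varphi$. At fixed $u$ we have $\omega\to\theta$ as $t\to\infty$. So $r$ times the projected integrand tends to $2\partial_uN(u,\theta)$. It is dominated by $\langle u\rangle^{-1-a}$. Hence $I(\infty)=N(\sigma,\theta)$.

Differentiation in $t$ applies $\partial_t+\theta\cdot\nabla$ to the integrand. We have
$$(\partial_t+\theta\cdot\nabla)(\partial_t-\theta\cdot\nabla)H=\Delta_\perp H-\mathcal DV+\Theta,$$
where $\Delta_\perp$ is the Laplacian of the plane and $\Theta$ is given by (3.5). After $\Pi_\theta$ is applied, the first two terms are tangential derivatives and integrate to zero. Therefore
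$$N-I(0)=\frac1{4\pi}\partial_\sigma\mathcal J[\Theta],\qquad\mathcal J[\Theta](\sigma,\theta)=\int_{\theta\cdot x\ge-\sigma}\Pi_\theta\Theta(\sigma+\theta\cdot x,x)\,dx.\tag{7.2}$$
The convergence of these integrals is part of the next step.

*Step 2: asymptotics of $\mathcal J$.* Consider any tensor of the form
$$\Theta=\chi r^{-2}n(u,\omega)\,L\otimes L+\mathcal O(s^{-2-c}\langle u\rangle^{-1}),\qquad n\in S^{-1-b}.\tag{7.3}$$
On the domain of integration, $s\gtrsim\langle\sigma\rangle$ and $dx=r\,dt\,du\,d\varphi$. The region $s\sim\varrho$ thus contributes $O(\varrho^{-c}\log(2+\varrho))$ to the integral of the remainder. Summing dyadically gives $O(\langle\sigma\rangle^{-\delta})$.

For the main term, use polar coordinates and substitute $u=\sigma-r(1-\theta\cdot\omega)$. The result is
$$\int_{\mathbb S^2}\mathcal K(\theta,\omega)\int_{-\infty}^\sigma\chi\,n(u,\omega)\,du\,d\omega .$$
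The kernel $\mathcal K$ is bounded. For $\sigma\ge5$ and $|u|\le\sigma/5$ we have $r\ge2\sigma/5$, so $\chi=1$. Consequently
$$\mathcal J[\Theta]=\mathbf 1_{\sigma>0}\int_{\mathbb S^2}\mathcal K(\theta,\omega)\Big(\int_{\mathbb R}n\,du\Big)d\omega+O(\langle\sigma\rangle^{-\delta}).\tag{7.4}$$

The operator $\mathcal J$ commutes with Lie derivatives along rotations, and
$$\partial_\sigma\mathcal J[\Theta]=-\theta^i\mathcal J[\partial_i\Theta],\qquad\sigma\partial_\sigma\mathcal J[\Theta]=\mathcal J[(z^\alpha\partial_\alpha+3)\Theta].$$
All these operations preserve the class (7.3). The operators $\partial_i$ and $z^\alpha\partial_\alpha+3$ replace $n$ by $-\omega_i\partial_un$ and $\partial_u(un)$, whose $u$-integrals vanish. Thus (7.4) implies $\partial_\sigma\mathcal J[\Theta]\in S^{-1-\delta}$. With $n=\frac12|N|^2$, formulas (7.2) and (7.4) give the first two claims.

*Step 3: momentum.* The tensor $\Theta$ is twice the linearized Einstein tensor. It is divergence-free, so $\int\Theta^{0\alpha}dx$ is independent of $t$. At $t=0$ this integral is $16\pi$ times the ADM four-momentum. By (3.5), it tends to $\frac12\int e\,(1,\omega)\,d\omega$ as $t\to\infty$. ∎

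## 8. The scattering map and its conservation laws

We take $a=\frac34$, so that $b=\frac12$ and $\beta=\frac14$. Fix $c$ with $\max(\delta,\frac14)<c<\frac12$, and put $c_0=\delta/2$.

### 8.1. Proof of Theorem 1.2(1) and Theorem 1.5

*The past.* Let $\check N(\sigma,\omega)=-N^-(-\sigma,\omega)$. Apply Corollary 5.2 to the admissible wave given by the second part of Lemma 3.4. We obtain a radiating solution in $H^{\check N}+\mathcal D\xi+\mathcal R_c$ with news $\check N$. Denote its data at $t=0$ by $(\gamma,-k)$.

Lemma 3.5 applies with exponent $c_0$ and with $f=0$. By Lemma 2.1(3), the time reflection of the resulting metric is a vacuum metric $g_-$ on $t\le0$ which satisfies (1.1). Its data $(\gamma,k)$ are small in the sense of Theorem 1.4(2).

*The future.* Lemma 6.2 and Proposition 6.3 give a radiating solution with data $(\gamma',k')$. Let $N$ be its news and put $e=\int|N|^2d\sigma$. By Lemma 6.2,
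$$N_{\rm lin}(\gamma',k')-N_{\rm lin}(\gamma,k)\in\partial_\sigma S^{-b},$$
and the two data sets have the same ADM momentum. Furthermore,
$$N_{\rm lin}(\gamma,-k)(-\sigma,-\theta)=N_{\rm lin}(\gamma,k)(\sigma,\theta),\qquad\mathcal K(-\theta,\omega)=\mathcal K(\theta,-\omega).$$
Apply Proposition 7.1 to the future solution at $(\sigma,\theta)$ and to the reflected past solution at $(-\sigma,-\theta)$, and subtract. We find
$$N(\sigma,\theta)+N^-(\sigma,-\theta)\in\mathcal N_\delta,$$
together with (1.5) and (1.6) for $N,e$ in place of $N^+,e^+$. In particular $N\in\mathcal N_\delta$, and $N$ is small there.

By Lemma 2.1(3), $H^N_{LL}|_{u=0}=\mathcal O(s^{-1-\delta})$. So Proposition 6.4 applies with $A=N$. It yields a metric $g_+$ on $t\ge0$, with data $(\gamma',k')$, which satisfies (1.1) with $N^+=N_f$. Passing from $N$ to $N_f$ changes neither $\int N\,d\sigma$ nor $e$. Hence (1.5) and (1.6) hold for $N^+$.

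*Gluing.* On $D_\pm=\{0\le\pm t\le\langle r\rangle/4\}$, the tensors $g_\pm-\eta$ are small in $S^{-a}$. Embed $g_\pm$ and $g_\Omega$ into the maximal development of $(\gamma,k)$. Let $\Phi_\pm$ be the resulting transition maps, so that $\Phi_\pm^*g_\Omega=g_\pm$.

At $t=0$ we have $\Phi_-=\mathrm{id}$ and $\Phi_+=\iota$, and unit normals are mapped to unit normals. Thus $d\Phi_\pm-I$ is small in $S^{-a}$ there. The Christoffel symbols are small in $S^{-1-a}$. Integrating (5.2) along $\partial_t$ shows that $\Phi_\pm$ maps all of $D_\pm$ into $\Omega$, with $\Phi_\pm-\mathrm{id}$ small in $S^{1-a}$.

Let $\tilde\chi\in S^0$ vanish for $|t|\le\langle r\rangle/10$ and equal $1$ for $|t|\ge\langle r\rangle/5$. Define
$$g=\big(\mathrm{id}+\tilde\chi\cdot(\Phi_\pm-\mathrm{id})\big)^*g_\Omega\ \text{ on }D_\pm,\qquad g=g_\pm\ \text{ for }\pm t\ge\langle r\rangle/5.$$
This is a smooth vacuum metric on $\mathbb R^4$. On $D_\pm$ it lies in $\eta+S^{-3/4}$, which is allowed by (1.1). Since $|g-\eta|+s|\partial g|$ is small, $g$ is globally hyperbolic and causally geodesically complete, by the argument at the end of §6.2. The convention of §2.2 gives $N^+\to0$ as $N^-\to0$. This proves Theorem 1.2(1).

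*Antipodal matching.* Let $y=\theta\cdot\omega$ and $F=(1-y)\log(1-y)$. As a function of $\theta$, the kernel $\mathcal K$ is the trace-free Hessian of $F$. On $\mathbb S^2$ we have
$$(\Delta+2)F=1+3y+2\log(1-y),\qquad \Delta\log(1-y)=4\pi\delta_\omega-1,$$
where $\delta_\omega$ is the Dirac mass at $\omega$. Hence
$$\nabla^A\nabla^B\mathcal K_{AB}=\tfrac12\Delta(\Delta+2)F=4\pi\delta_\omega-1-3\,\theta\cdot\omega .$$
Apply $\nabla^A\nabla^B$ to (1.6). By (1.5), only the Dirac mass contributes, and the right side becomes $\frac12(e^+(\theta)-e^-(-\theta))$. This is (1.7), and Theorem 1.5 is proved. ∎

### 8.2. Proof of Theorem 1.2(2) and Corollary 1.3

Let $g$ be the solution just constructed, and let $g'$ be another scattering solution with the same incoming news. After time reflection, $g'-g\in\mathcal R_{c_0}$. Proposition 5.3 gives an isometric embedding $\Phi$ of the region $\{t\le-T_1-r/2\}$ of $g$ into $g'$.

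The surface $\Sigma=\{t=-T_1-\frac23\langle r\rangle\}$ is a Cauchy surface for $g$. Its image $\Phi(\Sigma)$ is an entire, uniformly spacelike graph, and it lies in the region where $g'$ is close to $\eta$. An inextendible causal curve of the globally hyperbolic metric $g'$ leaves every compact set in both directions. It therefore meets $\Phi(\Sigma)$ exactly once, so $\Phi(\Sigma)$ is a Cauchy surface for $g'$.

Being causally complete, $(\mathbb R^4,g)$ is the maximal development of $\Sigma$. Hence $\Phi^{-1}$ extends to an isometric embedding $\Psi\colon(\mathbb R^4,g')\to(\mathbb R^4,g)$. Along the past time axis, $\Psi-\mathrm{id}\to0$ and $d\Psi\to I$.

We carry this information through spatial infinity. The Christoffel symbols of both metrics are $O(s^{-1}\langle|t|-r\rangle^{-1/2})$. Integrate (5.2) along the half circles $t^2+r^2=\varrho^2$, $\omega$ fixed, starting from $(-\varrho,0)$. As long as $d\Psi-I$ is small, the image curve stays in $s\sim\varrho$ and crosses the light cones transversally. The Christoffel symbols along both curves then have integrals $O(\varrho^{-1/2})$. By continuity, $d\Psi\to I$ uniformly at infinity. In particular $\Psi$ is proper, hence onto, and $g'$ is isometric to $g$.

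In the cone $r\le t/2$, the Christoffel symbols of both metrics are $O(t^{-2-c_0})$. By (5.2), along the future time axis we have $d\Psi-I=O(t^{-1-c_0})$, and $\Psi-\mathrm{id}$ tends to a constant vector. After translating $g$, we may assume that this vector is zero.

Fix $u_0>0$. In $u\ge-u_0-2$, the Christoffel symbols are $O(t^{-1}\langle u\rangle^{-1-c_0})$. Integrate (5.2) radially from the axis at a fixed large time, under the continuity assumption $|\Psi-\mathrm{id}|\le1$. This gives
$$|d\Psi-I|\lesssim t^{-1}\langle u_+\rangle^{-c_0},\qquad|\Psi-\mathrm{id}|\lesssim t^{-c_0}\qquad\text{for }u\ge-u_0 .$$
By (1.1), $r$ times the curvature tensor of a scattering solution is bounded, and
$$rR_{0i0j}\to-\tfrac12\partial_uN^+_{ij}\quad\text{as } r\to\infty,$$
locally uniformly in $(u,\omega)$. Since $\Psi$ preserves curvature, the two outgoing news tensors have the same $u$-derivative. Both decay, so they are equal. This proves Theorem 1.2(2).

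Finally, consider all scattering solutions for which, up to translations, $N^-$ lies in $\mathcal U$ and $N^+$ lies in the time reflection of $\mathcal U$. By Theorem 1.2(2) and its time reverse, the classes of $N^-$ and $N^+$ determine each other. By Theorem 1.2(1) and its time reverse, every sufficiently small element of $\mathcal N_\delta$ occurs both as $N^-$ and as $N^+$. This proves Corollary 1.3. ∎

## References

[Bi] L. Bieri, *An extension of the stability theorem of the Minkowski space in general relativity*, J. Differential Geom. 86 (2010).

[Bl] L. Blanchet, *Radiative gravitational fields in general relativity II*, Proc. Roy. Soc. London A 409 (1987).

[CBG] Y. Choquet-Bruhat and R. Geroch, *Global aspects of the Cauchy problem in general relativity*, Comm. Math. Phys. 14 (1969).

[Ch] D. Christodoulou, *Nonlinear nature of gravitation and gravitational-wave experiments*, Phys. Rev. Lett. 67 (1991).

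[CK] D. Christodoulou and S. Klainerman, *The Global Nonlinear Stability of the Minkowski Space*, Princeton University Press, 1993.

[COM] D. Christodoulou and N. O'Murchadha, *The boost problem in general relativity*, Comm. Math. Phys. 80 (1981).

[CP] P. T. Chruściel and T.-T. Paetz, *Solutions of the vacuum Einstein equations with initial data on past null infinity*, Class. Quantum Grav. 30 (2013).

[CR] G. Compère and S. Robert, *A proof of conservation laws in gravitational scattering: tails and breaking of peeling*, arXiv:2603.08705.

[DHR] M. Dafermos, G. Holzegel and I. Rodnianski, *A scattering theory construction of dynamical vacuum black holes*, J. Differential Geom. 126 (2024).

[Fr] H. Friedrich, *On purely radiative space-times*, Comm. Math. Phys. 103 (1986).

[H] P. Hintz, *Exterior stability of Minkowski space in generalized harmonic gauge*, arXiv:2302.13804.

[HLMS] T. He, V. Lysov, P. Mitra and A. Strominger, *BMS supertranslations and Weinberg's soft graviton theorem*, JHEP 05 (2015).

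[HV] P. Hintz and A. Vasy, *Stability of Minkowski space and polyhomogeneity of the metric*, Ann. PDE 6 (2020).

[IP] A. D. Ionescu and B. Pausader, *The Einstein–Klein–Gordon Coupled System*, Annals of Mathematics Studies 213, 2022.

[KK] I. Kadar and L. Kehrberger, *Scattering, polyhomogeneity and asymptotics for quasilinear wave equations from past to future null infinity*, arXiv:2501.09814.

[L] H. Lindblad, *On the asymptotic behavior of solutions to the Einstein vacuum equations in wave coordinates*, Comm. Math. Phys. 353 (2017).

[LOW] J. Luk, S.-J. Oh and C. Warnick, *Stability of the Minkowski spacetime in Newman–Unti gauge*, arXiv:2606.31090.

[LP] P. D. Lax and R. S. Phillips, *Scattering Theory*, Academic Press, 1967.

[LR] H. Lindblad and I. Rodnianski, *The global stability of Minkowski space-time in harmonic gauge*, Ann. of Math. 171 (2010).

[LS] H. Lindblad and V. Schlue, *Scattering from infinity for semilinear wave equations satisfying the null condition or the weak null condition*, arXiv:1711.00822.

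[MTW] C. W. Misner, K. S. Thorne and J. A. Wheeler, *Gravitation*, Freeman, 1973.

[Pr] K. Prabhu, *Conservation of asymptotic charges from past to future null infinity: supermomentum in general relativity*, arXiv:1902.08200.

[Sh] D. Shen, *Global stability of Minkowski spacetime with minimal decay*, arXiv:2310.07483; *Global stability of Minkowski spacetime with borderline decay*, arXiv:2611.36865.

[St] A. Strominger, *On BMS invariance of gravitational scattering*, JHEP 07 (2014).

[Th] K. S. Thorne, *Gravitational-wave bursts with memory: the Christodoulou effect*, Phys. Rev. D 45 (1992).

[Wa] F. Wang, *Radiation field for Einstein vacuum equations with spacial dimension $n\ge4$*, arXiv:1304.0407.

[We] S. Weinberg, *Infrared photons and gravitons*, Phys. Rev. 140 (1965).

[Yu] D. Yu, *Modified wave operators for a scalar quasilinear wave equation satisfying the weak null condition*, Comm. Math. Phys. 382 (2021).
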